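\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Out}{\operatorname{Out}(\F_n)}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Quasi-isometric rigidity of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in rank $n\ge 3$, every quasi-isometry of Culler--Vogtmann Outer space is at bounded distance from an element of $\Out$. This holds for the Lipschitz metric and for its symmetrization. When graphs with separating edges are admitted, it remains true for the Lipschitz metric and fails for the symmetrization. The proof shows that the volume entropy of a graph is a coarse invariant, and uses this to recognize the regions of Outer space indexed by non-separating spheres.
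\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the large-scale geometry of Outer space. Let $\F_n$ be the free group of rank $n$, and let $\X$ be Outer space as defined by Culler and Vogtmann \cite{CV}. Its points are the marked metric graphs of rank $n$ and volume one that have no separating edges. We write $\X^+$ for the larger space in which separating edges are allowed. If $\ell_x(g)$ denotes the length in $x$ of the conjugacy class of $g$, then the \emph{Lipschitz metric} and its \emph{symmetrization} are
\[
d(x,y)=\log\sup_{g\neq 1}\frac{\ell_y(g)}{\ell_x(g)},\qquad \rho(x,y)=\max\{d(x,y),d(y,x)\}.
\]
Francaviglia and Martino proved that for $n\geq 3$ the isometries of Outer space are exactly the elements of $\Out$ \cite{FM12}. We show that the same is true of the quasi-isometries.

The argument needs less than a quasi-isometry. Given a non-decreasing function $\kappa\colon[0,\infty)\to[0,\infty)$, call a self-map $f$ a \emph{$\kappa$--coarse equivalence for $\rho$} if there is a self-map $\bar f$ such that
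\[
\rho(fx,fy)\le\kappa(\rho(x,y)),\qquad \rho(\bar fx,\bar fy)\le\kappa(\rho(x,y)),
\]
and such that $f\bar f$ and $\bar ff$ move every point at most $\kappa(0)$. For a coarse equivalence for $d$, replace $\rho$ by $d$ in the two displayed inequalities. Closeness of points and of maps is always measured with $\rho$. A coarse equivalence for $d$ is thus also one for $\rho$, and a quasi-isometry is a coarse equivalence with $\kappa$ affine.

\begin{theorem}\label{thm:main}
Let $n\ge3$. For every $\kappa$--coarse equivalence $f$ of $(\X,\rho)$ there is a unique $\Phi\in\Out$ at bounded distance from $f$. The bound depends only on $n$ and $\kappa$.
\end{theorem}

In particular, the rank can be read off from the large-scale geometry.

\begin{corollary}
For $n\geq 3$, the quasi-isometry groups of $(\X,d)$ and $(\X,\rho)$ are both isomorphic to $\Out$. Outer spaces of distinct ranks $m,n\ge3$ are not quasi-isometric.
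\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the natural homomorphism from $\Out$ to either quasi-isometry group is a bijection. A quasi-isometry between two spaces induces an isomorphism of their quasi-isometry groups, and $\Out$ has virtual cohomological dimension $2n-3$ \cite{CV}.
\end{proof}

For most purposes there is no need to distinguish $\X$ from $\X^+$. Here the distinction changes the answer.

\begin{theorem}\label{thm:sep}
Let $n\ge3$.
\begin{enumerate}
\item Every coarse equivalence of $(\X^+,d)$ is at bounded distance from a unique element of $\Out$.
\item There is a quasi-isometry of $(\X^+,\rho)$ that is not at bounded distance from any element of $\Out$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the free group counterpart of the quasi-isometric rigidity of Teichm\"uller space, due to Eskin--Masur--Rafi \cite{EMR} and Bowditch \cite{Bow}. Those proofs analyze quasi-flats by means of subsurface projections and distance formulas. How much of the geometry of surfaces carries over to free groups is also the question behind the work of Clay--Qing--Rafi \cite{CQR} on paths in the sphere graph, which was our starting point. We use no distance formula, and no information about geodesics or quasi-flats.

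The earlier rigidity theorems in this setting concern maps that preserve some structure exactly. They treat isometries of Outer space \cite{FM12,AK} and automorphisms of its spine \cite{BV}, of the sphere graph \cite{AS} and of the free factor complex \cite{BB}. There are also theorems on commensurations \cite{FH,HW} and measure equivalences \cite{GH} of $\Out$. Of these we use the theorem of Bestvina--Bridson \cite{BB}. The plan of first showing that cusps go to cusps is taken from Schwartz's work on rank one lattices \cite{Sch}. We do not prove quasi-isometric rigidity of the group $\Out$ with its word metric. The action on $\X$ is not cocompact, and our proof depends on the thin part.

\subsection*{Summary of other results}
Unlike Teichm\"uller space, Outer space does not have bounded geometry. Sliding the end of a long edge along any path of length one changes a graph by a bounded amount, and a thin graph has very many such paths. We show in Section~\ref{sec:entropy} that the logarithm of the number of separated points near $x$ is comparable to the volume entropy $h(x)$. Consequently every coarse equivalence preserves entropy up to a bounded factor, and preserves the thick part (Proposition~\ref{prop:entropy}).

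A non-separating sphere in the connected sum of $n$ copies of $S^1\times S^2$ corresponds to a conjugacy class of free factors $A$ of rank $n-1$. The \emph{cusp} $\calC_A$ is the set of graphs in which $A$ has small volume. Proposition~\ref{prop:cusps} shows that a coarse equivalence permutes the cusps.

\subsection*{Outline of the proof}
A graph in a cusp has one long edge. Its two ends give two independent directions in which the space branches about $e^{h(x)}$ ways, and all other directions branch far less. The competing thin regions have at least three such directions. In Section~\ref{sec:cusps} we tell two from three using Ramsey's theorem and Sperner's lemma. In Section~\ref{sec:factors} we show that the resulting permutation of the cusps comes from $\Out$, so we may take it to be trivial. A graph with two long edges is determined, up to bounded distance, by the cusps that pass near it, and so it is coarsely fixed. In Section~\ref{sec:inside} a degree argument carries this conclusion from the boundary of a cusp to its interior. Theorem~\ref{thm:main} is assembled in Section~\ref{sec:proof}, and Theorem~\ref{thm:sep} is proved in Section~\ref{sec:sep}.

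\section{Outer space and its cusps}\label{sec:prelim}

In this section we collect the distance estimates that we need. Throughout, $n\ge3$. Until Section~\ref{sec:sep}, $f$ is a $\kappa$--coarse equivalence of $(\X,\rho)$ with coarse inverse $\bar f$. The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on $n$, on $\kappa$, and on any bounds assumed in the statement at hand. The word \emph{bounded} is used in the same sense.

\subsection{Maps between trees}
Unless stated otherwise, a \emph{tree} is a simplicial metric tree with a free minimal isometric action of a free group of rank between $2$ and $n$. Maps between trees are equivariant. We write $|p-q|$ for distance in a tree, and $\vol$ and $\sys$ for the volume and the shortest loop length of the quotient. The formulas for $d$ and $\rho$ make sense for two trees of the same group, whatever their volumes. We use two standard facts.

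\begin{itemize}
\item The least Lipschitz constant of a map $T\to T'$ is $e^{d(T,T')}$. The supremum defining $d(T,T')$ is attained on a \emph{candidate} of $T$, that is, an embedded circle, figure eight or barbell in the quotient graph \cite{FM11}. A candidate crosses each edge at most twice.
\item (Bounded cancellation \cite[Lemma~3.1]{BFH97}.) An $L$--Lipschitz map $T\to T'$ sends each segment or line into the $CL\vol(T)$--neighborhood of the geodesic with the corresponding endpoints.
\end{itemize}

For a non-trivial finitely generated subgroup $B$, let $T_B(x)$ be its minimal subtree in the universal cover $\tilde x$, and let $v_B(x)$ be the volume of $T_B(x)/B$. A Lipschitz map $\tilde x\to\tilde y$, followed by closest point projection, maps $T_B(x)$ onto $T_B(y)$. Hence
\begin{equation}\label{eq:vol}
v_B(y)\le e^{d(x,y)}v_B(x).
\end{equation}

\begin{lemma}\label{lem:tree}
\begin{enumerate}
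\item If two non-commuting elements move each of the points $p$ and $q$ by at most $D$, then $|p-q|\le 3D$.
\item Any two $L$--Lipschitz maps $T\to T'$ are within $6L\vol(T)$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
If two axes share a segment longer than the sum of the translation lengths, then a commutator fixes a point, so the two elements commute. In (1), both $p$ and $q$ are within $D/2$ of both axes. If $|p-q|>3D$, the axes would share a segment longer than $2D$. For (2), the group is generated by elements that move a given point $p\in T$ at most $2\vol(T)$. Apply (1) to the two images of $p$.
\end{proof}

\begin{lemma}\label{lem:feet}
Let $x,y\in\X^+$ with $d(x,y)\le R$, and let $B$ be a free factor of rank at least two with $v_B(x)\le1$. Suppose that $T_B$ and $gT_B$ are disjoint in both $\tilde x$ and $\tilde y$, and at distance at most $4$ in $\tilde x$. Let $q_x\in T_B(x)$ and $q_y\in T_B(y)$ be the points closest to $gT_B$. Then every $e^R$--Lipschitz map $\phi\colon T_B(x)\to T_B(y)$ satisfies $|\phi(q_x)-q_y|\le Ce^R$.
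\end{lemma}

\begin{proof}
Let $\psi$ be an $e^R$--Lipschitz map $\tilde x\to\tilde y$ followed by the projection to $T_B(y)$. By bounded cancellation, $\psi(gT_B(x))$ lies within $Ce^R$ of $q_y$. Hence so does $\psi(q_x)$. Now compare $\phi$ with $\psi$ using Lemma~\ref{lem:tree}(2).
\end{proof}

\subsection{Twists}\label{sec:twists}
Let $x\in\X^+$, where for the moment we allow vertices of valence two. Let $\Theta\subset x$ be a connected subgraph whose fundamental group $B$ has rank at least two, and let $\tilde\Theta$ be its $B$--invariant lift. Choose $k$ distinct ends of edges that are not in $\Theta$ but are attached to it, and assume that these edges have length at least $c$. Lift the ends so that they are attached at points $q_1,\dots,q_k\in\tilde\Theta$.

For $w=(w_1,\dots,w_k)\in B^k$, reattach the $j$-th lift at $w_jq_j$ and extend equivariantly. We call the result $x(w)$. The quotient graph has not changed, so $x(w)$ is the image of $x$ under some $\Phi_w\in\Out$.

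\begin{lemma}\label{lem:twist}
If $\Delta=\max_j|w_jq_j-w'_jq_j|$, then
\[
\log\Delta-C\le\rho(x(w),x(w'))\le\log(1+\Delta)+C.
\]
\end{lemma}

\begin{proof}
For the upper bound, use the map that is the identity on the translates of $\tilde\Theta$ and stretches the chosen edges. For the lower bound, fix $j$. As $x$ has no vertex of valence one, there is a reduced path of length at most $2$ that leaves $\Theta$ by the $j$-th end and next meets $\Theta$ at its endpoint. Its lift joins $\tilde\Theta$ to a translate $g\tilde\Theta$, with $g$ independent of $w$. In $x(w)$, the subtrees $T_B$ and $gT_B$ are at most $4$ apart, and the point of $T_B$ closest to $gT_B$ is within $1$ of $w_jq_j$. Apply Lemma~\ref{lem:feet} to the identity map of $T_B$.
\end{proof}

\subsection{Cusps}
Put $\eps_0=1/(3n)$. For a free factor $A$ of rank $n-1$ and $\eps\le\eps_0$, define
\[
\calC_A(\eps)=\{x\in\X\mid v_A(x)\le\eps\},\qquad \calC_A=\calC_A(\eps_0).
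\]
These sets depend only on the conjugacy class of $A$. If $\eta$ is an edge of $x\in\X$, then $x-\eta$ is connected, has rank $n-1$, and has no vertex of valence one, since $x$ has no separating edge.

\begin{lemma}\label{lem:cusp}
A point $x\in\X$ lies in $\calC_A(\eps)$ if and only if it has an edge $\eta$ such that $x-\eta$ has volume at most $\eps$ and fundamental group conjugate to $A$. Distinct cusps are disjoint, and each $\calC_A(\eps)$ is path connected.
\end{lemma}

\begin{proof}
If $v_A(x)\le\eps$, then the image of $T_A(x)$ misses the longest edge $\eta$. So $A$ is conjugate into $\pi_1(x-\eta)$, and these free factors are equal because they have the same rank. This gives the first two claims. For the third, shrink a maximal tree of $x-\eta$ to reach a rose. Any two roses in the cusp differ by Nielsen moves that preserve $A$. Each such move is realized by a path through a graph with two vertices, in which $\eta$ persists and no edge separates.
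\end{proof}

If $x$ has an edge $\eta$ of length at least $c$, then shrinking $x-\eta$ shows that $x$ is at bounded distance from the cusp of $\pi_1(x-\eta)$.

We now put coordinates on $\calC_A$. Choose $t$ with $\F_n=A*\langle t\rangle$. For $x\in\calC_A$ write $T_x=T_A(x)$. A single lift of the long edge joins $T_x$ to $tT_x$, and it has length at least $1/2$. Let $p_1(x)$ and $t\,p_2(x)$ be its endpoints, so that $p_1(x),p_2(x)\in T_x$. The triple $(T_x,p_1(x),p_2(x))$ determines $x$. For $u_1,u_2\in A$, replacing $t$ by $u_1tu_2^{-1}$ replaces $p_j(x)$ by $u_jp_j(x)$ for every $x$ in the cusp.

\begin{lemma}\label{lem:coord}
Let $x,y\in\calC_A$ and $L\geq 1$.
\begin{enumerate}
\item If an $L$--Lipschitz map $\phi\colon T_x\to T_y$ satisfies $|\phi(p_j(x))-p_j(y)|\le L$ for $j=1,2$, then $d(x,y)\le\log 6L$.
\item If $d(x,y)\le\log L$, then $L$--Lipschitz maps $\phi\colon T_x\to T_y$ exist, and each of them satisfies $|\phi(p_j(x))-p_j(y)|\le CL$.
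\item Suppose that, for $j=1,2$, every $w\in A$ that moves $p_j(x)$ at most $3$ moves $p_j(y)$ at most $L$. Then $d(x,y)\le\log 18L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend $\phi$ linearly over the long edge. Part (2) follows from Lemma~\ref{lem:feet} with $g=t^{\pm1}$.

For (3), let $g$ be a candidate of $T_x$, conjugated so that its axis passes within $\eps_0$ of $p_1(x)$. Let $m=\lfloor 2/\ell_x(g)\rfloor$, which is at least $1/\ell_x(g)$. Then $g^m$ moves $p_1(x)$ at most $3$, so $\ell_y(g)\le L/m\le L\ell_x(g)$. Hence there is an $L$--Lipschitz map $\phi\colon T_x\to T_y$. Two non-commuting elements move $p_j(x)$ at most $1$, so they move both $\phi(p_j(x))$ and $p_j(y)$ at most $L$. Apply Lemma~\ref{lem:tree}(1) and part (1).
\end{proof}

\section{Entropy and stars}\label{sec:entropy}

The aim of this section is to show that $f$ preserves volume entropy up to a bounded factor.

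\subsection{Volume entropy}
Let $\Gamma$ be a connected metric graph of rank between $2$ and $n$, and let $o$ be a point of its universal cover. Let $\nu(R)$ be the number of group elements that move $o$ at most $R$. The \emph{entropy} of $\Gamma$, or of its universal cover, is
\[
h(\Gamma)=\lim_{R\to\infty}\frac{\log\nu(R)}{R}.
\]
Scaling $\Gamma$ by $\lambda$ divides $h$ by $\lambda$. Passing to a subgraph does not increase $h$, and $\log h$ is $1$--Lipschitz with respect to $\rho$.

\begin{lemma}\label{lem:rays}
Suppose that $\vol(\Gamma)\le1$, and write $h=h(\Gamma)$.
\begin{enumerate}
\item $h\le\log\nu(3)$, and $\log\nu(R)\le 46Rh$ for all $R\ge1$.
\item There are at least $e^{h/2}$ rays from $o$, any two of which share a segment of length at most $8$.
\item $h\ge c\,(1+\log(1/\sys\Gamma))$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element that moves $o$ at most $R$ is a product of $\lceil R\rceil$ elements that move it at most $3$. This gives $h\le\log\nu(3)$.

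Choose two members $g_1,g_2$ of a basis that move $o$ at most $2$. An element $u$ is determined by the cosets $u\langle g_1\rangle$ and $u\langle g_2\rangle$. So for $g=g_1$ or $g=g_2$, the elements counted by $\nu(R)$ include representatives $u_1,\dots,u_N$ of $N\ge\sqrt{\nu(R)}$ distinct cosets of $\langle g\rangle$. Let $r_\alpha$ be the ray from $o$ to $u_\alpha g^{+\infty}$. It joins the axis of $u_\alpha gu_\alpha^{-1}$ within distance $R+1$. Distinct translates of the axis of $g$ share a segment of length at most $4$. So any two of these rays share at most $E=R+5$. Taking $R=3$ proves (2).

For the same reason, each $r_\alpha$ shares at most $E$ with the ray from $o$ to $g^{-\infty}$. Let $Y_\alpha$ be the set of points $z$ such that $[o,z]$ shares more than $E$ with $r_\alpha$. These sets are disjoint. Choose $m$ so that $g^m$ has translation length in $(3E,3E+2]$. Then $u_\alpha g^m$ maps $o$ and every $Y_\beta$ into $Y_\alpha$. The elements $u_\alpha g^m$ therefore generate a free semigroup, and each moves $o$ at most $4R+19\le23R$. Thus $h\ge(\log N)/(23R)$, which completes (1).

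Powers of a shortest loop show that $\nu(3)\ge\max\{2,1/\sys\Gamma\}$. So (3) follows from (1).
\end{proof}

By (3) and scaling, $\vol(T)h(T)\ge c$ for every tree $T$. Also $h$ is bounded on each set $\{x\in\X \mid \sys(x)\ge\delta\}$, as this set is cocompact. So for a sequence in $\X$, the systole tends to $0$ if and only if the entropy tends to $\infty$.

\begin{lemma}\label{lem:cover}
For any tree $T$, the trees $T'$ with $\rho(T,T')\le R$ can be covered by at most $\exp(C_R\vol(T)h(T))$ sets of diameter at most $1$.
\end{lemma}

\begin{proof}
Scale so that $\vol(T)=1$. Each edge of $T'$ has length at most $e^R$. So there is a homotopy equivalence of the quotient graphs, compatible with the markings, that sends each vertex of $T'$ to the base point and each edge to a loop of length at most $e^{2R}+2$. These loops determine the marking of $T'$. By Lemma~\ref{lem:rays}(1), at most $\exp(C_Rh(T))$ marked graphs occur. On a fixed marked graph, $\rho$ is the supremum distance between the vectors of logarithms of lengths of candidates. So a number of sets bounded in terms of $R$ suffices for each marked graph.
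\end{proof}

\begin{lemma}\label{lem:thin}
Let $x\in\X$ and remove from it some edges, each of length at least $c$. Then $h(x)\le C\max\mu(\Theta)$, where $\Theta$ runs over the remaining components, and $\mu(\Theta)$ is $h(\Theta)$, $1+\log(1/\sys x)$ or $1$ according as $\Theta$ has rank at least two, one or zero. In particular, if $\eta$ has length at least $c$, then $h(x-\eta)\le h(x)\le Ch(x-\eta)$.
\end{lemma}

\begin{proof}
A loop of length at most $3$ crosses the removed edges boundedly many times. Between crossings it follows a reduced path of length at most $3$ in some component $\Theta$. There are at most $e^{C\mu(\Theta)}$ such paths. Now use Lemma~\ref{lem:rays}(1).
\end{proof}

\subsection{Stars}
The next definition describes a coarse copy of a product of $k$ trees, each a union of $N$ rays with a common origin.

\begin{definition}
A \emph{$k$--star with $N$ legs} is a map $G\colon\mathbb Z_{\ge0}^k\times\{1,\dots,N\}^k\to\X$ for which there are a constant $C_0$ and a function $\Lambda(r)$ such that:
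\begin{itemize}
\item[(S1)] $G(s,\alpha)$ does not depend on $\alpha_l$ when $s_l=0$;
\item[(S2)] $\rho(G(s,\alpha),G(s',\alpha))\le C_0$ when $\|s-s'\|_\infty\le1$;
\item[(S3)] $\rho(G(s,\alpha),G(s,\alpha'))\ge r$ when $s_l\ge\Lambda(r)$ and $\alpha_l\ne\alpha'_l$ for some $l$.
\end{itemize}
We call $C_0$ and $\Lambda$ the \emph{parameters} of the star, and $G(0,\alpha)$ its \emph{center}.
\end{definition}

The image of a star under $f$ or $\bar f$ is a star, with parameters controlled by the old ones and $\kappa$.

\begin{lemma}\label{lem:star}
Let $x$ and $\Theta$ be as in Section~\ref{sec:twists}, with $k$ chosen ends, and let $x_0\in\X$ be at bounded distance from $x$. Then $x_0$ is the center of a $k$--star with at least $e^{h(\Theta)/2}$ legs and uniform parameters.
\end{lemma}

\begin{proof}
Take rays $r_\alpha$ from a point $o\in\tilde\Theta$ as in Lemma~\ref{lem:rays}(2), and choose the lifts $q_j$ within $1$ of $o$. Pick $w(s,\alpha)\in B$ so that $w(s,\alpha)o$ is within $1$ of $r_\alpha(s)$, with $w(0,\alpha)=1$. Let $G(s,\alpha)$ be the image of $x_0$ under $\Phi_w$, where $w_j=w(s_j,\alpha_j)$. This point is at bounded distance from $x(w)$, so (S2) and (S3) follow from Lemma~\ref{lem:twist}.
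\end{proof}

\begin{proposition}\label{prop:entropy}
For all $x\in\X$ we have $c\,h(x)\le h(fx)\le C\,h(x)$. In particular, $\sys(x_i)\to0$ if and only if $\sys(fx_i)\to0$.
\end{proposition}

\begin{proof}
Let $\eta$ be the longest edge of $x$. By Lemmas~\ref{lem:thin} and~\ref{lem:star}, applied with $\Theta=x-\eta$, the point $x$ is the center of a $1$--star with at least $e^{ch(x)}$ legs. Its image under $f$ provides $e^{ch(x)}$ points at bounded distance from $fx$ that are pairwise at least $2$ apart. By Lemma~\ref{lem:cover}, $h(x)\le Ch(fx)$. The same argument for $\bar f$ gives the other inequality.
\end{proof}

\section{Coarse equivalences permute the cusps}\label{sec:cusps}

A point deep in a cusp is the center of a $2$--star with $e^{ch(x)}$ legs, one factor for each end of the long edge. We first show that there is no room for a third factor.

\begin{lemma}\label{lem:no3}
Let $x_i\in\calC_A$ with $v_A(x_i)\to0$. There is no sequence of $3$--stars $G_i$ with common parameters such that $G_i$ has center $x_i$ and $N_i\ge e^{ch(x_i)}$ legs.
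\end{lemma}

\begin{proof}
Suppose there is. Let $\Lambda$ be a large integer, to be chosen in terms of the parameters, and let $Q=\{0,\dots,\Lambda\}^3$. For $s\in Q$, the point $G_i(s,\alpha)$ is within $C_0\Lambda$ of $x_i$. So for large $i$ it lies in $\calC_A$, and its tree $T_i(s,\alpha)$ is within $C_0\Lambda$ of $T_{x_i}$.

\emph{Step 1: making the trees independent of $\alpha$.}
We have $\vol(T_{x_i})h(T_{x_i})=o(h(x_i))$. So by Lemma~\ref{lem:cover}, the trees $T_i(s,\alpha)$ are covered by $N_i^{o(1)}$ sets of diameter at most $1$. Color $\alpha$ by recording, for each $s\in Q$, a set that contains $T_i(s,\alpha)$. This uses $N_i^{o(1)}$ colors. A theorem of Erd\H os \cite{Erd} says that for every $m$ there is $\delta>0$ such that, for $N$ large, each subset of $\{1,\dots,N\}^3$ of density at least $N^{-\delta}$ contains a product of three $m$--element sets. Hence there are monochromatic boxes whose sides tend to infinity with $i$.

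For each $s$, let $T_i(s)$ be one of the trees $T_i(s,\alpha)$ with $\alpha$ in the box. For $j=1,2$, let $z_j(s,\alpha)\in T_i(s)$ be the image of $p_j(G_i(s,\alpha))$ under an $e$--Lipschitz map $T_i(s,\alpha)\to T_i(s)$.

\emph{Step 2: passing to a homogeneous limit.}
Write $\alpha<\alpha'$ if the inequality is strict in all three coordinates. By Lemma~\ref{lem:coord}(2), the distances $|z_j(s,\alpha)-z_j(s,\alpha')|$ are bounded independently of $i$. Color each pair $\alpha<\alpha'$ by the list of these distances, for $j=1,2$ and $s\in Q$, rounded to an accuracy that tends to $0$ slowly. By the product Ramsey theorem \cite{GRS}, there is a sub-box with sides of size five in which all such pairs have the same color. We identify it with $\{1,\dots,5\}^3$, preserving the orders.

For each $j$ and $s$, take an ultralimit of the trees $T_i(s)$, based at one of the points $z_j(s,\alpha)$. It is an $\mathbb R$--tree. The volumes tend to $0$, so by Lemma~\ref{lem:tree}(2) all uniformly Lipschitz sequences of maps $T_i(s)\to T_i(s')$ have the same limit. These limits are therefore bi-Lipschitz homeomorphisms, compatible with composition. We may thus regard the ultralimits as a single topological tree $Y_j$ with a family of tree metrics $|\cdot|_s$. The limit points $z_j(s,\alpha)\in Y_j$ have the following properties.
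\begin{itemize}
\item[(a)] $z_j(s,\alpha)$ does not depend on $\alpha_l$ when $s_l=0$.
\item[(b)] $|z_j(s,\alpha)-z_j(s,\alpha')|_s$ has the same value $D_j(s)$ for all $\alpha<\alpha'$.
\item[(c)] $|z_j(s,\alpha)-z_j(s',\alpha)|_s\le D_0$ when $\|s-s'\|_\infty\le1$, where $D_0$ does not depend on $\Lambda$.
\item[(d)] If $s_l=\Lambda$ and $\alpha_l\neq\alpha'_l$, then $|z_j(s,\alpha)-z_j(s,\alpha')|_s>2D_0$ for some $j$.
\end{itemize}
Here (c) follows from (S2) and Lemma~\ref{lem:coord}(2). If the conclusion of (d) fails, Lemma~\ref{lem:coord}(1) bounds $\rho(G_i(s,\alpha),G_i(s,\alpha'))$ in terms of $D_0$ for infinitely many $i$. By (S3), we can choose $\Lambda$ to rule this out.

\emph{Step 3: Sperner's lemma.}
Let $\beta^k=(k,k,k)$ for $k=1,2,3$, and let $W=\{4,5\}^3$. Let $m_j(s)$ be the median of the three points $z_j(s,\beta^k)$. For $\alpha\in W$, these three points and $z_j(s,\alpha)$ are pairwise equidistant by (b). Hence all four are at distance $D_j(s)/2$ from $m_j(s)$.

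Say that $j$ is \emph{active} at $s$ if $D_j(s)>2D_0$. In that case, partition $W$ according to the component of $Y_j-\{m_j(s)\}$ that contains $z_j(s,\alpha)$. By (b), this partition separates $(4,4,4)$ from $(5,5,5)$. So it separates two elements of $W$ that differ in just one coordinate. Let $\iota_j(s)\in\{1,2,3\}$ be the least coordinate for which this happens. By (a), $\iota_j(s)\neq l$ when $s_l=0$.

Suppose that $j$ is active at both $s$ and $s'$, where $\|s-s'\|_\infty\le1$. By (c), the arc from $z_j(s,\alpha)$ to $z_j(s',\alpha)$ misses $m_j(s)$ whenever $\alpha\in W$ or $\alpha=\beta^k$. It follows that $m_j(s')=m_j(s)$ and that the two partitions agree. Thus $\iota_j(s)=\iota_j(s')$.

The set $\{s\in[0,\Lambda]^3\mid\max_l s_l=\Lambda\}$ is a disk, bounded by the three arcs $\{s_l=0\}$. Triangulate it by cutting each unit square in two. At every vertex $s$ some $j$ is active, by (d) and because two points indexed by $W$ are at most $D_j(s)$ apart. Choose such a $j$ and label $s$ by $\iota_j(s)$. By Sperner's lemma, some triangle has three different labels. But two of its vertices use the same $j$, and so they have the same label. This is a contradiction.
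\end{proof}

\begin{proposition}\label{prop:cusps}
There is a permutation $f_*$ of the conjugacy classes of free factors of rank $n-1$ with the following property. For every $\eps\le\eps_0$ there is $\eps'>0$, depending only on $n$, $\kappa$ and $\eps$, such that $f(\calC_A(\eps'))\subset\calC_{f_*A}(\eps)$ for all $A$.
\end{proposition}

\begin{proof}
We claim that for some $\eps'$, every point of $f(\calC_A(\eps'))$ lies in some $\calC_{A'}(\eps)$. If not, there are $\kappa$--coarse equivalences $f_i$ and points $x_i$ with $v_A(x_i)\to0$ such that $y_i=f_i(x_i)$ lies in no $\calC_{A'}(\eps)$. (We may take $A$ fixed by applying elements of $\Out$.) The entropies $h(x_i)$ and $h(y_i)$ are comparable and tend to infinity.

First we show that short circles do not account for the entropy of $y_i$. Fix $\lambda>1$, and let $x_i'$ be obtained from $x_i$ by scaling the complement of the long edge by $\lambda$ and restoring the volume. Then $\rho(x_i,x'_i)$ is bounded in terms of $\lambda$, and $h(x'_i)\le Ch(x_i)/\lambda$ by Lemma~\ref{lem:thin}. Lemma~\ref{lem:rays}(3) and Proposition~\ref{prop:entropy} give
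\[
\log(1/\sys y_i)\le C_\lambda+Ch(f_ix_i')\le C_\lambda+Ch(y_i)/\lambda ,
\]
where $C$ does not depend on $\lambda$. Therefore $\log(1/\sys y_i)=o(h(y_i))$.

Pass to a subsequence in which the $y_i$ have the same underlying graph, and each edge is either \emph{short}, with length tending to $0$, or \emph{long}, with length bounded below. Constants in the rest of the claim may depend on this lower bound, but not on $i$. By Lemma~\ref{lem:thin} and the previous paragraph, the union of the short edges has a component $\Theta$ of rank at least two with $h(\Theta)\ge ch(y_i)$, along a further subsequence. Let $\eta$ be a long edge. Then $\Theta\subset y_i-\eta$. The rank of $\Theta$ is not $n-1$, since $y_i$ is in no $\calC_{A'}(\eps)$. So some edge $\eta'$ of $y_i-\eta$ is attached to $\Theta$ without lying in it, and $\eta'$ is long.

Slide both ends of $\eta$ to $\Theta$ along paths of length at most $1$ in $y_i-\eta$. This moves $y_i$ a bounded distance in $\X^+$. Now three ends of long edges are attached to $\Theta$: the two ends of $\eta$ and one end of $\eta'$. By Lemma~\ref{lem:star}, $y_i$ is the center of a $3$--star with at least $e^{ch(y_i)}$ legs and with parameters independent of $i$. The images of these stars under $\bar f_i$ are centered at bounded distance from $x_i$, contradicting Lemma~\ref{lem:no3}. This proves the claim.

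By \eqref{eq:vol}, if $\eps$ is small then the sets $\calC_{A'}(\eps)$ are pairwise more than $\kappa(1)$ apart. Since $\calC_A(\eps')$ is path connected, its image lies in just one of them. This defines $f_*$, and $\bar f_*$ is its inverse.
\end{proof}

Every point of $\calC_A$ is at bounded distance from $\calC_A(\eps')$. So $f$ takes points at bounded distance from $\calC_A$ to points at bounded distance from $\calC_{f_*A}$.

\section{Cusps and free factors}\label{sec:factors}

We now identify the permutation $f_*$, and show that it determines $f$ away from the cusps.

\subsection{Linked spheres}
Let $\calS$ be either the set of non-separating spheres or the set of separating spheres. We record a sphere by the free factor system of its complement. This is the class of a free factor of rank $n-1$ in the first case, and a pair $\{B_1,B_2\}$ of classes with $\F_n=B_1*B_2$ in the second. The second case is needed only in Section~\ref{sec:sep}. A finite subset of $\calS$ is \emph{linked} if some primitive element is carried by all its members.

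We use the following theorem of Bestvina--Bridson \cite{BB}: for $n\ge3$, every automorphism of the poset of conjugacy classes of proper non-trivial free factors of $\F_n$ is induced by a unique element of $\Out$.

\begin{lemma}\label{lem:linked}
A permutation of $\calS$ that preserves both linked and unlinked finite sets is induced by a unique element of $\Out$.
\end{lemma}

\begin{proof}
Let $\calP$ be the set of conjugacy classes of free factors of rank one. For a free factor system $\calF$, let $\calP(\calF)$ be the set of those carried by $\calF$. We need three facts.

(i) Two free factor systems have a meet, formed by the non-trivial intersections of conjugates of their members, and $\calP(\calF\wedge\calF')=\calP(\calF)\cap\calP(\calF')$. Descending chains of free factor systems terminate. See \cite[Section~2.6]{BFH00}.

(ii) If $B,B_1,\dots,B_k$ are free factors and $\calP(B)\subset\bigcup\calP(B_i)$, then $B$ is conjugate into some $B_i$. Otherwise, by (i), finitely many proper free factors of $B$ would carry all its primitive elements. But finitely many proper summands of $H_1(B)$ cannot contain all primitive vectors.

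(iii) If $B$ is a proper free factor and $a\in\calP-\calP(B)$, then some member of $\calS$ carries $B$ but not $a$. Indeed, write $\F_n=B*\langle t_1,\dots,t_k\rangle$. The cyclic word $a$ involves some $t_i$. Let $A$ be generated by $B$ and the other $t_j$. In the non-separating case use $A$. In the separating case use one of $\{A,\langle t_i\rangle\}$ and $\{A,\langle t_iu\rangle\}$, where $1\ne u\in A$.

For $a\in\calP$, let $\calS_a$ be the set of members of $\calS$ that carry $a$. By (i), a family all of whose finite subsets are linked is contained in some $\calS_a$. By (iii), no $\calS_a$ contains another. So the sets $\calS_a$ are exactly the maximal such families. The given permutation therefore induces a permutation of $\calP$ that respects the sets $\calP(\sigma)$, $\sigma\in\calS$.

Call a subset of $\calP$ \emph{closed} if it is an intersection of a non-empty family of sets $\calP(\sigma)$. By (i), a closed set has the form $\calP(\calF)$. By (iii), $\calP(B)$ is closed for each proper free factor $B$. By (ii), the sets $\calP(B)$ are exactly the non-empty closed sets that are not finite unions of smaller closed sets, and inclusion among them is inclusion of free factors up to conjugacy. We obtain an automorphism of the poset of free factors, and hence an element of $\Out$. This element induces the given permutation, because $\calP(\sigma)$ determines $\sigma$. It is unique because the action on $\calS$ determines the action on the poset.
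\end{proof}

\begin{proposition}\label{prop:induced}
The permutation $f_*$ is induced by an element of $\Out$.
\end{proposition}

\begin{proof}
We claim that $\{A_1,\dots,A_k\}$ is linked if and only if there is a sequence $x_i$ with $\sys(x_i)\to0$ whose distances to the cusps $\calC_{A_1},\dots,\calC_{A_k}$ are bounded independently of $i$. This condition is preserved by $f$ and $\bar f$, by Propositions~\ref{prop:entropy} and~\ref{prop:cusps}, so Lemma~\ref{lem:linked} will finish the proof.

Given such a sequence, the shortest loop of $x_i$ is embedded, hence primitive. For large $i$ it has length less than $1/2$ at a point of each cusp. So it misses the long edge there, and is carried by each $A_j$.

Conversely, suppose that each $A_j$ carries the primitive element $a$. Choose a rose in each $\calC_{A_j}$ with a petal representing $a$, and shrink that petal to length $1/i$. The changes of marking between these roses can be chosen to be isometries on that petal. Their Lipschitz constants are then bounded independently of $i$.
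\end{proof}

\subsection{Graphs with two long edges}
Composing $f$ with an element of $\Out$ does not change $\kappa$. From now until Section~\ref{sec:proof}, we assume that $f_*$ is the identity.

\begin{proposition}\label{prop:outside}
For every $\eps>0$ there is $C_\eps$ such that $\rho(x,fx)\le C_\eps$ whenever $x$ lies in no $\calC_A(\eps)$.
\end{proposition}

\begin{proof}
It suffices to bound $d(x,fx)$. Indeed, by Proposition~\ref{prop:cusps} the point $fx$ also lies outside the deep part of every cusp, so the same bound for $\bar f$ controls $d(fx,x)$. Constants in this proof depend on $\eps$.

Let $\eta$ be the longest edge of $x$ and let $A=\pi_1(x-\eta)$. After moving $x$ a bounded distance, we may assume that $x\in\calC_A$ and that $x-\eta$ contains an edge $\eta'$ of length at least $c$. Choose $y\in\calC_A$ at bounded distance from $fx$. We verify the hypothesis of Lemma~\ref{lem:coord}(3) for $j=1$. The case $j=2$ is symmetric.

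Write $p=p_1(x)$ and $q=p_1(y)$. Remove the lifts of $\eta'$ from $T_x$, and let $B<A$ be the stabilizer of the component that contains $p$. Then $B\ne1$. This is clear if $x-\eta-\eta'$ is connected, since $n\geq 3$. Otherwise each of its two components receives just two edge ends, and cannot be a tree because the vertices of $x$ have valence at least three.

Suppose that $w\in A$ moves $p$ at most $4$. Let $x(w)$ be the twist of $x$ with $p_1=wp$, and let $\tilde\eta$ be the lift of $\eta$ that joins $T_A$ to $tT_A$. Remove the lifts of $\eta'$ from the universal cover of $x(w)$, and let $A_w$ be the stabilizer of the component that contains $\tilde\eta$. It is a free factor of rank $n-1$, and $A_w\cap A=wBw^{-1}$. Since $\eta'$ is long, $x(w)$ is at bounded distance from $\calC_{A_w}$. Hence so are $x$ and $y$, and \eqref{eq:vol} gives $v_{A_w}(y)\le C$.

The axis of some element of $A_w$ crosses $\tilde\eta$ in $x(w)$. It does so in $y$ as well, because collapsing the translates of $T_A$ gives the same tree in both cases. So $q\in T_{A_w}(y)\cap T_y$. The quotient of this intersection by $A_w\cap A$ embeds in $T_{A_w}(y)/A_w$, so it has bounded volume. Therefore $q$ is at bounded distance from $wT_B(y)$. That is,
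\begin{equation}\label{eq:near}
w^{-1}q\text{ is at bounded distance from }T_B(y).
\end{equation}

Choose $\gamma\in A-B$ that moves $p$ at most $1$. If $w$ moves $p$ at most $3$, then \eqref{eq:near} for $w$ and for $w\gamma$ shows that $w^{-1}q$ is at bounded distance from both $T_B(y)$ and $\gamma T_B(y)$.

The set of points with this property has bounded diameter. To see this, let $A'$ be the group $A_w$ for $w=1$, and choose $y'\in\calC_{A'}$ at bounded distance from $y$. Since $B<A'$ and $\gamma\notin A'$, the subtrees $T_B(y')$ and $\gamma T_B(y')$ are disjoint. So the points near both of them form a bounded set. A Lipschitz map $\tilde y\to\tilde y'$ is a uniform quasi-isometry by Lemma~\ref{lem:tree}(2), and it coarsely preserves minimal subtrees by bounded cancellation. The same statement therefore holds in $\tilde y$.

Thus $|w^{-1}q-q|\le C$ whenever $w$ moves $p$ at most $3$, as required.
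\end{proof}

\section{The interior of a cusp}\label{sec:inside}

It remains to control $f$ deep in a cusp, where no other cusp passes nearby. The idea is that a small set separates each of the two tree directions. A disk whose boundary links these two separating sets must meet their intersection, and we have enough disks to force this to happen near a prescribed point.

Fix $\eps_1$ so that $f(\calC_A(\eps_1))\subset\calC_A$ for all $A$. Let $x\in\calC_A(\eps_1)$, and put
\[
y=fx,\qquad T=T_x,\qquad \eps=\vol(T),\qquad h=h(T).
\]
Then $h\ge c/\eps$. Call a quantity \emph{small} if it is $e^{o(h)}$ as $\eps\to0$, uniformly in $x$, $A$ and $f$. Any fixed power of $1/\eps$ is small. So is $1/\sys T$, since Lemma~\ref{lem:rays}(3) and scaling give $\log(\eps/\sys T)\le C\eps h$.

Let $o$ be the midpoint of a longest edge of $T$. It divides $\partial A$ into two sets $P^+$ and $P^-$. For any $A$--tree $T'$, let $H(T')$ be the convex hull of $P^-$ in $T'$, and let $\Fr(T')$ be the topological frontier of $H(T')$.

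\begin{lemma}\label{lem:frontier}
Let $T'$ and $T''$ be $A$--trees of volume at most $1$.
\begin{enumerate}
\item If $\rho(T',T'')\le R$, then any $e^R$--Lipschitz map $T'\to T''$ sends $H(T')$ and $\Fr(T')$ into the $C_R$--neighborhoods of $H(T'')$ and $\Fr(T'')$ respectively.
\item If $\rho(T,T')\le R$, then $\Fr(T')$ lies in the $1$--neighborhood of a subtree of total length at most $Ce^{4R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The statement for $H$ is bounded cancellation. Given $q\in\Fr(T')$ and $K>0$, there is a point $q'$ whose distances to $q$ and to $H(T')$ both equal $K$. Apply the statement for $H$ to a map $T''\to T'$, and use Lemma~\ref{lem:tree}(2). This shows that if $K$ is large in terms of $R$, then the image of $q'$ is outside $H(T'')$. So the image of $q$ is near both $H(T'')$ and its complement.

(2) Let $\phi\colon T'\to T$ be $e^R$--Lipschitz and linear on edges. The edge containing $o$ has length at least $\eps/(3n)$, and $\vol(T')\le e^R\eps$. By averaging, some interior point of this edge has at most $3ne^{2R}$ preimages. Composing $\phi$ with a map $T\to T'$, we see from Lemma~\ref{lem:tree}(2) that these preimages are pairwise at most $12e^{2R}$ apart. Their convex hull $Z$ thus has total length at most $Ce^{4R}$.

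Each component of $T'-Z$ has all its ends in $P^+$ or all in $P^-$. A component of the first kind misses $H(T')$. In a component of the second kind, everything beyond the first branch point is interior to $H(T')$. Hence $\Fr(T')$ lies within $\vol(T')$ of $Z$.
\end{proof}

\begin{lemma}\label{lem:degree}
There is a constant $D$ such that the following holds when $\eps$ is sufficiently small. For any choice of $t$ for which $p_1(x)$ and $p_2(x)$ are within $10$ of $o$, both $p_1(y)$ and $p_2(y)$ are within $D$ of $\Fr(T_y)$. Moreover, $\Fr(T_y)$ is covered by a small number of balls of radius $2$.
\end{lemma}

\begin{proof}
\emph{Step 1: a family of disks.}
There are lines $L_1,\dots,L_N\colon\mathbb R\to T$, with $N\ge e^{h/2}/2$, such that $L_\alpha(0)=o$, such that $L_\alpha(\pm\infty)\in P^\pm$, and such that any two of them meet only in a bounded neighborhood of $o$. Indeed, half the rays from $o$ given by Lemma~\ref{lem:rays}(2) end on the same side. In a connected graph of rank at least two with no vertex of valence one, any oriented edge can be joined to any other by a reduced path that uses each oriented edge at most once. So some element of $A$ that moves $o$ at most $2\eps$ carries that side into the other. Use the chosen ends and their images.

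Let $m$ be the integer with $\eps_1/e<e^m\eps\le\eps_1$, and let $\Lambda\geq 1$ be a constant to be chosen below. For $(s_1,s_2,k)\in[-\Lambda,\Lambda]^2\times[0,m]$, let $\Psi_\alpha(s_1,s_2,k)$ be the following point of $\calC_A(\eps_1)$. Its tree is $T$ scaled by $e^k$. Its $j$-th attaching point is a translate of $p_j(x)$ that lies, in the metric of $T$, within $\eps$ of $L_\alpha(s_j)$. We call $k$ the \emph{level}.

Let $\Delta$ be the boundary of this box with the open face $k=m$ removed. It is a disk, consisting of a \emph{lid} at level $0$ and four \emph{walls}. Triangulate the lid and walls with mesh at most $e^{-m}$. By Lemma~\ref{lem:coord}(1), $\Psi_\alpha$ sends the vertices of each triangle to points at a bounded distance from each other that does not depend on $\Lambda$. It sends the lid to within $C_\Lambda$ of $x$. By Proposition~\ref{prop:outside}, $f$ moves the points at level $m$ a bounded distance.

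\emph{Step 2: each disk contains a critical point.}
For $z\in\calC_A$, let $b_j(z)$ be the distance from $p_j(z)$ to $H(T_z)$. By Lemmas~\ref{lem:coord}(2) and~\ref{lem:frontier}(1), moving $z$ a bounded distance changes $1+b_j(z)$ by a bounded factor. The same is true with $\Fr$ in place of $H$.

On the side $s_j=-\Lambda$ of $\partial\Delta$ we have $b_j\circ\Psi_\alpha\le1$. So $b_j\circ f\circ\Psi_\alpha\le D_1$ there, for a constant $D_1$ independent of $\Lambda$. On the side $s_j=\Lambda$ we have $b_j\circ\Psi_\alpha\ge e^m/2$. So $b_j\circ f\circ\Psi_\alpha>D_1$ there, once $\eps$ is small.

Give each vertex of $\Delta$ two labels in $\{0,1\}$, where the $j$-th records whether $b_j\circ f\circ\Psi_\alpha>D_1$. Extend the labels linearly over triangles. By the Poincar\'e--Miranda theorem, the value $(\frac12,\frac12)$ is attained, so both labels are non-constant on some triangle. For each $j$, the image under $f\circ\Psi_\alpha$ of some vertex of this triangle satisfies $0<b_j\le C$, and its $j$-th attaching point is then within $C$ of the frontier. Hence there is a constant $D_2$, independent of $\Lambda$, such that the image $z$ of any vertex of the triangle is \emph{critical}: both $p_1(z)$ and $p_2(z)$ are within $D_2$ of $\Fr(T_z)$.

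If, for some $\alpha$, this triangle lies in the lid, then $y$ is within $C_\Lambda$ of a critical point, and the first assertion of the lemma follows. We show that the triangle cannot lie in a wall for every $\alpha$.

\emph{Step 3: there are few critical points.}
Let $\calT_k$ be the set of trees $T_{fz}$, where $z$ is a value of some $\Psi_\alpha$ at a level in $[k,k+1]$. Let $\omega_k\leq 1$ be the supremum of their volumes. By Proposition~\ref{prop:cusps}, $\omega_k\to0$ as $\eps\to0$ for each fixed $k$. By Lemma~\ref{lem:thin} and Proposition~\ref{prop:entropy}, every $T'\in\calT_k$ satisfies
\[
\vol(T')\,h(T')\le C\omega_ke^{-k}h .
\]
The set $\calT_0$ has diameter at most $C_\Lambda$, and each tree in $\calT_{k+1}$ is at bounded distance from one in $\calT_k$. By Lemma~\ref{lem:cover} and induction, each $\calT_k$ is covered by at most
\[
\exp\Bigl(C_\Lambda\, h\sum_{i\ge0}\omega_ie^{-i}\Bigr)
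\]
sets of diameter at most $1$. This number is small, by dominated convergence. There are at most $m+1$ values of $k$, so the union of the $\calT_k$ is also covered by a small number of such sets.

Any value $z$ of $\Psi_\alpha$ is joined to level $m$ by at most $m+1$ bounded steps, and $f$ is close to the identity at level $m$. So $\rho(T_{fz},T)\le C(m+1)$. Since $e^m\le1/\eps$, Lemma~\ref{lem:frontier}(2) shows that $\Fr(T_{fz})$ is covered by a small number of balls of radius $2$. The same reasoning applies to $z=x$, which gives the second assertion of the lemma.

Choose one tree $T'$ in each set of our cover. Given a critical point $fz$, carry its two attaching points to the corresponding $T'$ by an $e$--Lipschitz map. Each lands at bounded distance from one of the balls that cover $\Fr(T')$. By Lemma~\ref{lem:coord}(1), the tree $T'$ and these two balls determine $fz$ up to a bounded distance $D_3$, which does not depend on $\Lambda$. So the critical points in the images of all the maps $f\circ\Psi_\alpha$ are covered by a small number of sets of diameter at most $D_3$.

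\emph{Step 4: the walls are far apart.}
Put $r=\kappa(D_3)+2\kappa(0)$. Suppose that a wall point of $\Psi_\alpha$ is within $r$ of a wall point of $\Psi_\beta$. By Lemma~\ref{lem:coord}(2), applied to a rescaling of the identity map of $T$, one of the points $L_\alpha(\pm\Lambda)$ is within $Ce^r$ of $L_\beta$. We choose $\Lambda$ so large that this forces $\alpha=\beta$.

The images under $f$ of the walls of distinct disks are then more than $D_3$ apart. By Step 3, only a small number of them contain a critical point. As $N\ge e^{h/2}/2$, some disk has no critical point on its walls when $\eps$ is sufficiently small.
\end{proof}

\begin{proposition}\label{prop:inside}
If $\eps$ is sufficiently small, then $d(x,fx)\le C$.
\end{proposition}

\begin{proof}
Choose $t$ so that both $p_j(x)$ are within $1$ of $o$. Fix $j$, and put $p=p_j(x)$ and $q=p_j(y)$. Suppose that $u\in A$ moves $p$ at most $6$. We can change $t$ so as to replace $p_j$ by $u^{-1}p_j$, leaving the other attaching point alone. So Lemma~\ref{lem:degree} shows that $u^{-1}q$ is within $D$ of $\Fr(T_y)$. Hence all such points $u^{-1}q$ are covered by a small number $M$ of sets of diameter at most $D'=2D+4$.

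Let $U$ be the set of elements of $A$ that move $p$ at most $3$. It has at least $e^h$ members, by Lemma~\ref{lem:rays}(1). Fix $w\in U$, and color each $u\in U$ by a pair of covering sets that contain $u^{-1}q$ and $(wu)^{-1}q$. If $u$ and $u'$ have the same color, then $u'u^{-1}$ moves both $q$ and $w^{-1}q$ at most $D'$.

Some color class has at least $e^h/M^2$ members. Fix $u$ in it and let $u'$ range over it. The elements $u'u^{-1}$ move $p$ at most $6$. A cyclic subgroup contains at most $1+12/\sys T$ such elements, which is a small number. So two of the elements $u'u^{-1}$ do not commute. By Lemma~\ref{lem:tree}(1), $|wq-q|\le3D'$. This holds for every $w\in U$, and Lemma~\ref{lem:coord}(3) completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

All the pieces are now in place. We recall the statement.

\medskip\noindent{\bf Theorem~\ref{thm:main}.} {\it Let $n\ge3$. For every $\kappa$--coarse equivalence $f$ of $(\X,\rho)$ there is a unique $\Phi\in\Out$ at bounded distance from $f$. The bound depends only on $n$ and $\kappa$.}

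\begin{proof}
By Proposition~\ref{prop:induced}, after composing with an element of $\Out$ we may assume that $f_*$ is the identity. Fix $\eps$ small enough for Proposition~\ref{prop:inside}. That proposition bounds $d(x,fx)$ when $x$ lies in some $\calC_A(\eps)$, and Proposition~\ref{prop:outside} bounds it otherwise. The same applies to $\bar f$, so
\[
d(fx,x)\le d(fx,\bar ffx)+\kappa(0)\le C .
\]
Thus $\rho(x,fx)\le C$ for all $x$.

For uniqueness, suppose that $\Phi\in\Out$ moves all points a bounded distance. By \eqref{eq:vol}, it takes points deep in any cusp into the same cusp. So it fixes the class of every free factor of rank $n-1$, and it is trivial by Lemma~\ref{lem:linked}.
\end{proof}

\section{Separating edges}\label{sec:sep}

In this last section we prove Theorem~\ref{thm:sep}. We begin by describing the points of $\X^+$ that are close to $\X$.

\begin{lemma}\label{lem:reduce}
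If $x\in\X^+$ has a non-separating edge $\eta$ of length at least $c$, then $x$ is at bounded distance from $\X$.
\end{lemma}

\begin{proof}
Order the edges by length, except that $\eta$ is placed last. Let $\zeta$ be the last separating edge. Let $\Theta$ be the component containing $\zeta$ of the union of $\zeta$ and the earlier edges. Some later edge $\eta'$ is attached to $\Theta$, and $\eta'$ does not separate. Slide that end of $\eta'$ within $\Theta$ until it has crossed $\zeta$. The distance travelled is at most $C$ times the length of $\eta'$, so $x$ moves a bounded amount.

Now $\zeta$ does not separate. No later edge has become separating, since this can be tested after collapsing $\Theta$. Remove any hanging trees and repeat. After at most $3n$ steps, no separating edge is left. Finally, erase the vertices of valence two and rescale.
\end{proof}

For a separating sphere $\sigma=\{B_1,B_2\}$ and $\eps\le\eps_0$, let
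\[
U_\sigma(\eps)=\{x\in\X^+\mid v_{B_1}(x)+v_{B_2}(x)\le\eps\},\qquad U_\sigma=U_\sigma(\eps_0).
\]
The longest edge of a graph in $U_\sigma$ misses subgraphs that carry all of the homology. So this edge separates, and its two sides have groups $B_1$ and $B_2$. Thus the sets $U_\sigma$ are pairwise disjoint. Each $U_\sigma(\eps)$ is path connected, because the two sides and their attaching points can be varied independently.

\begin{proof}[Proof of Theorem~\ref{thm:sep}(1)]
Let $f$ be a coarse equivalence of $(\X^+,d)$. Say that $x$ is \emph{$(R,D)$--directed} if, whenever $d(x,y),d(x,y')\le R$, there is $z$ with $d(y,z),d(y',z)\le D$.

Every $x\in U_\sigma(e^{-R}\eps_0)$ is $(R,1)$--directed. Indeed, $y$ and $y'$ lie in $U_\sigma$ by \eqref{eq:vol}. Testing on candidates shows that we may take for $z$ a graph in $U_\sigma$ with both sides shrunk sufficiently.

Conversely, given $\eps$ there is $R$ such that a point $x$ lying in no $U_\sigma(\eps)$ is not $(R,D)$--directed for any $D$. It is enough to find spheres $\sigma\ne\sigma'$ such that, for every $\delta>0$, both $U_\sigma(\delta)$ and $U_{\sigma'}(\delta)$ contain points $y$ with $d(x,y)\le R$. For small $\delta$, a point $z$ as in the definition would then lie in both $U_\sigma$ and $U_{\sigma'}$. There are two cases.
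\begin{itemize}
\item Two separating edges of $x$ have length at least $\eps/(3n)$. Shrink the complement of one or the other.
\item A non-separating edge $\eta$ has length at least $\eps/(3n)$. Shrink $x-\eta$, slide the ends of $\eta$ together, and fold the resulting loop into a long edge ending in a short loop. Two ways of sliding, differing by an embedded circle $u$ in $x-\eta$, give $\sigma=\{A,\langle t\rangle\}$ and $\sigma'=\{A,\langle tu\rangle\}$, where $A=\pi_1(x-\eta)$.
\end{itemize}
Directedness is preserved by $f$ and $\bar f$, up to a change of constants. As at the end of Proposition~\ref{prop:cusps}, we get a permutation $f_*$ of the separating spheres such that $f(U_\sigma(\eps'))\subset U_{f_*\sigma}(\eps)$, with $\eps'$ depending only on $\eps$ and $f$.

Next, $\sys(x_i)\to0$ if and only if there are $y_i$ with $d(y_i,x_i)$ bounded and $d(x_i,y_i)\to\infty$. In one direction, lengthen an edge of a shortest loop. In the other, if the $x_i$ are uniformly thick then so are the $y_i$, and $d$ is symmetric up to bounded multiplicative and additive errors on the thick part \cite{AKB}. So $f$ preserves the condition $\sys(x_i)\to0$. The proof of Proposition~\ref{prop:induced} now applies, using graphs in $U_\sigma$ that have a loop edge representing $a$. By Lemma~\ref{lem:linked}, we may assume that $f_*$ is the identity.

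Let $x\in\X$, and take $\sigma$ and $\sigma'$ as in the second case above, with $\eta$ the longest edge. Then $U_\sigma$ and $U_{\sigma'}$ both contain points $y$ with $d(fx,y)\le C$. Some embedded circle in $fx$ has non-zero exponent sum in $t$. It cannot be carried by both $\sigma$ and $\sigma'$, so its length in $fx$ is at least $c$. By Lemma~\ref{lem:reduce}, $fx$ is at bounded distance from $\X$. The same holds for $\bar f$. So $f$ induces a coarse equivalence of $\X$, and by Theorem~\ref{thm:main} we may assume that it moves the points of $\X$ a bounded distance.

Finally, let $x\in\X^+$ and let $g$ be a candidate of $x$. As $n\ge3$, the loop $g$ misses some non-separating edge. Add $1$ to the length of that edge and halve all lengths, to get $z\in\X^+$. Then $d(z,x)\le\log2$, and $\rho(z,fz)\le C$ by Lemma~\ref{lem:reduce}. Therefore
\[
\ell_{fx}(g)\le C\ell_{fz}(g)\le C\ell_z(g)\le C\ell_x(g).
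\]
This bounds $d(x,fx)$, and the same argument for $\bar f$ bounds $d(fx,x)$. Uniqueness follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}(2)]
Write $\F_n=A*\langle b\rangle$, let $\sigma=\{A,\langle b\rangle\}$, and set
\[
s_1(x)=\log\frac{\eps_0}{2v_A(x)},\qquad s_2(x)=\log\frac{\eps_0}{2\ell_x(b)} .
\]
Both functions are $1$--Lipschitz for $\rho$. The set $U=\{s_1\geq 0,\ s_2\ge0\}$ is contained in $U_\sigma$. For $x\in U$, let $fx$ be obtained by multiplying the length of the loop $b$ by $e^{-\min\{s_1,s_2\}}$ and adjusting the separating edge to keep the volume equal to one. Let $f$ be the identity outside $U$.

This map is a bijection, and on $U$ its inverse multiplies the length of $b$ by $e^{\min\{s_1,s_2/2\}}$. So each $F\in\{f,f^{-1}\}$ multiplies that length by $e^{u(x)}$, where $u$ is $1$--Lipschitz for $\rho$ and vanishes outside $U$. Also $\rho(x,Fx)\le|u(x)|+1$.

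If $x$ or $y$ lies outside $U$, then $|u(x)|,|u(y)|\le\rho(x,y)$, and so $\rho(Fx,Fy)\le3\rho(x,y)+2$. If both lie in $U$, consider a candidate $g$ of $Fx$. If $g$ is carried by $A$, then $F$ does not change its length. If $g=b$, the ratio of its two lengths changes by a factor of at most $e^{\rho(x,y)}$. Otherwise $g$ crosses the separating edge twice and the loop $b$ once, so its length is at least $1$ and $F$ changes it by a bounded factor. Hence $\rho(Fx,Fy)\le2\rho(x,y)+C$. Thus $f$ is a quasi-isometry of $(\X^+,\rho)$.

The map $f$ fixes $\X$ pointwise. By Theorem~\ref{thm:main}, the only element of $\Out$ that could be at bounded distance from it is the identity. But $\rho(x,fx)\ge\min\{s_1(x),s_2(x)\}$ on $U$, and this is unbounded.
\end{proof}

\end{document}
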